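\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\rr}{\mathbb{R}^2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\tk}{\tilde\kappa}

\title{Finite Time Blowup of Classical Solutions to the Two-Dimensional Barotropic Compressible Navier-Stokes Equations with Constant Viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
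We show that classical solutions of the barotropic compressible Navier-Stokes equations in the plane, with constant viscosities and no external force, can become singular in finite time. The pressure is the strictly increasing function $P=\rho^\ga(1+\ve\cos(\omega\log\rho))$, where $\omega$ is a small constant, $\ga>1$ is close to $1$, and $\ve=(\ga-1)^{1/6}$. The initial data are smooth and radially symmetric, and the density is supported in an annulus. The enclosed vacuum cavity collapses at a time $T^*$, the maximal density grows like $(T^*-t)^{-1/\ga}$, and the velocity becomes unbounded. All physical viscosity coefficients are allowed. Blowup follows from explicit inequalities on the radial data, and no parameter has to be tuned.
\end{abstract}

\section{Introduction and main results}

The motion of a viscous barotropic gas in the plane is governed by
\begin{equation}\label{ns}
\begin{cases}\rho_t+\div(\rho u)=0,\\
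(\rho u)_t+\div(\rho u\otimes u)+\na P(\rho)=\mu\Delta u+\na((\mu+\lambda)\div u),\end{cases}
\end{equation}
for the density $\rho\ge0$ and the velocity $u$, where $x\in\rr$ and $t\ge0$. In this paper the viscosities are constants with
\begin{equation}\label{visc}
\mu>0,\qquad \mu+\lambda\ge0,\qquad \nu\triangleq2\mu+\lambda,
\end{equation}
and the pressure is a power law with a small modulation,
\begin{equation}\label{pres}
P(\rho)=\rho^\ga\bigl(1+\ve\cos(\omega\log\rho)\bigr),\qquad \ga=1+\ve^6,\qquad 0<\ve,\omega\le\tfrac14 .
\end{equation}
We study the Cauchy problem with vacuum at infinity and with
\begin{equation}\label{init}
\rho(x,0)=\rho_0(x),\qquad \rho u(x,0)=\rho_0u_0(x).
\end{equation}

For $P=\rho^\ga$ and $\lambda=b\rho^\beta$ with $\beta\ge0$, Li-Liang \cite{LL} proved that this problem has a unique local strong solution, which is classical for more regular compatible data. The basic question is whether such solutions are global. The answer is positive when the bulk viscosity grows fast enough. This theory began with Vaigant-Kazhikhov \cite{VK}, who needed $\beta>3$. For the Cauchy problem the condition was lowered to $\beta>4/3$ by Huang-Li \cite{HL}, to $\beta>1$ by Fan-Jiang-Li-L\"u \cite{FJLL}, and to $\beta=1$ by Li-Liang-Ye \cite{LLY}; see \cite{FHL} for the torus. For constant viscosities, global regularity is known under smallness conditions \cite{LX,LS,WW}, for large bulk viscosity \cite{DM}, and for radial flows in domains that exclude the origin \cite{CK,DWYZ}. Large data have global weak solutions \cite{Li,Fe}. Their regularity has remained open even for the radial solutions of \cite{Ho1,JZ}; see the discussion in \cite{HSYY}.

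In three dimensions, singularities were constructed by Merle-Rapha\"el-Rodnianski-Szeftel \cite{MRRS}; see also \cite{BCG,CGSS}. These works start from a self-similar implosion of the Euler equations that is fast enough for viscosity to be a perturbation. The corresponding two-dimensional profiles are not fast enough. The other negative results that we know of are of a different kind. The example of Vaigant \cite{Va} is driven by an unbounded force. The theorems of Xin \cite{Xi} and Li-Wang-Xin \cite{LWX} require the velocity to lie in an inhomogeneous Sobolev space, which is not required in \cite{LL}. To our knowledge, no singularity formation from smooth data has been established for \eqref{ns}--\eqref{visc} in $\rr$ with an increasing pressure comparable to $\rho^\ga$, $\ga>1$. We establish it here for the law \eqref{pres}, using data of the following type.

\begin{definition}\label{def}
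We call $(\rho_0,u_0)$ \emph{cavity data} if $0\le\rho_0\in C_0^\infty(\rr)$ is radial and is positive exactly on an annulus $0<R_0<|x|<R_1$, if $u_0\in C^\infty(\rr)$ is a radial function times $x$ with $\na u_0\in L^2(\rr)$, and if
\begin{equation}\label{comp}
-\mu\Delta u_0-(\mu+\lambda)\na\div u_0+\na P(\rho_0)=\rho_0g\quad\mbox{for some }g\in C_0^\infty(\rr).
\end{equation}
\end{definition}

Cavity data satisfy all the regularity and compatibility conditions of \cite{LL}. They generate a unique classical solution on a maximal interval $[0,T^*)$; see Lemma \ref{local}. We denote by $R(t)$ the radius of the vacuum disc around the origin.

\begin{theorem}\label{t1}
There is $\omega_0>0$ such that for every $\omega\in(0,\omega_0]$ there is $\ga_0>1$ with the following property. Let $\ga\in(1,\ga_0]$, let $P$ be given by \eqref{pres}, and let $\mu,\lambda$ satisfy \eqref{visc}. Then there are cavity data for which $T^*<\infty$. Moreover, for some $C>0$ and all $t\in[0,T^*)$,
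\begin{equation}\label{rates}
\begin{cases}
C^{-1}\le (T^*-t)^{1/\ga}\|\rho(t)\|_{L^\infty}\le C,\\
C^{-1}\le (T^*-t)\|\na u(t)\|_{L^\infty}\le C,\\
C^{-1}\le (T^*-t)^{-\frac{\ga+1}{2\ga}}R(t)\le C,\\
C^{-1}\le (T^*-t)^{\frac{\ga-1}{2\ga}}\|u(t)\|_{L^\infty}.
\end{cases}
\end{equation}
\end{theorem}

We add some remarks.

\begin{remark}
The conclusion holds for all cavity data that satisfy the inequalities \eqref{data} below, and the data built in Section 5 satisfy them with room to spare. In this sense the blowup is stable among radial cavity data. In contrast, the constructions in \cite{MRRS,BCG} select the data so as to remove finitely many unstable modes.
\end{remark}

\begin{remark}
The pressure \eqref{pres} is smooth for $\rho>0$ and satisfies $C^{-1}\rho^{\ga-1}\le P'\le C\rho^{\ga-1}$. It is genuinely nonlinear, that is, $(\rho^2P')'>0$. Also, $|\rho^n\p_\rho^n(P-\rho^\ga)|\le C_n\ve\rho^\ga$ for every $n$. Thus no assumption of this kind on the pressure can give global regularity for constant viscosities. The function $P$ is not convex when $\ve$ is small. The modulation is essential to our proof, and we do not settle the case of the exact power law $P=\rho^\ga$.
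\end{remark}

\begin{remark}
If $\omega\log l\in2\pi\mathbb Z$, the system is invariant under
\[
(\rho,u)\mapsto\bigl(l\rho,\,l^{(\ga-1)/2}u\bigr)\bigl(l^{(\ga+1)/2}x,\,l^\ga t\bigr),
\]
which divides the energy by $l$. Hence either the initial energy or $\|\rho_0\|_{L^\infty}$ can be made arbitrarily small in Theorem \ref{t1}. The rates \eqref{rates} are those of this scaling, so viscosity is not negligible at the singularity.
\end{remark}

Let us describe the idea of the proof. A shell of gas falls into the cavity at a large Mach number $M$. The viscosity does not vanish in vacuum, so the cavity resists with a stress close to $2\nu/(T^*-t)$. For $P=\rho$ and $M=\infty$, the layer of gas next to the cavity has an exact equilibrium, with constant speed and density $\nu/(T^*-t)$. In self-similar variables, perturbations of the effective viscous flux solve the Ornstein-Uhlenbeck equation on a half-line with a Dirichlet condition, and therefore decay. Only the Mach number is neutral.

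Three small effects move $M$. Per unit of logarithmic time, the curvature of the cavity contributes $O(1/M)$, and the growth of the sound speed contributes $-\kappa M$, where $\kappa=(\ga-1)/(2\ga)$. The modulation of $P$ acts as a force that is periodic in logarithmic time. Its first order effect has mean zero. The key fact, proved in Lemma \ref{profile}, is that its second order effect is an acceleration. On average,
\begin{equation}\label{heur}
\frac{dM}{d\sigma}\approx\alpha\ve^2-\kappa M+O(1/M),\qquad \alpha>0,\qquad \sigma=\log\frac{R(0)}{R(t)}.
\end{equation}
Thus $M$ is trapped near $\alpha\ve^2/\kappa$, and the collapse never stops.

To justify this we apply the maximum principle to the effective viscous flux of \cite{Ho2,Li}. Maximum principles for this quantity were used in one dimension by Constantin-Drivas-Nguyen-Pasqualotto \cite{CDNP}. Our barrier covers the whole shell, including its two vacuum boundaries. We then derive \eqref{heur} from a Gaussian average of the momentum equation. Following a neutral mode to second order in this way is familiar from the semilinear heat equation \cite{FK}. For the inviscid collapse of a cavity, see Hunter \cite{Hu}.

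Section 2 contains the local theory, the Lagrangian equations and the computation of $\alpha$. Section 3 gives pointwise estimates, Section 4 controls the Mach number, and Section 5 completes the proof of Theorem \ref{t1}.

\section{Preliminaries}

Replacing $(\rho,u)(x,t)$ by $(\rho,u)(\nu x,\nu t)$, we assume from now on that $\nu=1$. We write
\[
\Lambda(s)\triangleq\cos\omega s,\qquad k\triangleq\frac{\rho P'(\rho)}{P(\rho)}=1+\ve\Lambda'(\log\rho)+O(\ve^2),\qquad \dot u\triangleq u_t+u\cdot\na u .
\]

\begin{lemma}\label{local}
For cavity data, the problem \eqref{ns}--\eqref{init} has a unique classical solution in the class of \cite[Theorems 1.1 and 1.2]{LL} on a maximal interval $[0,T^*)$. In particular, for $T<T^*$,
\begin{equation}\label{reg}
\begin{cases}
\rho\in C([0,T];W^{2,4}),\quad \na u\in L^\infty(0,T;H^1)\cap L^1(0,T;W^{1,4}),\\
\sqrt\rho\, u_t\in L^\infty(0,T;L^2),\quad u_t\in L^2(0,T;L^2_{\rm loc}),\quad \na u_t\in L^2(0,T;L^2).
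\end{cases}
\end{equation}
If $T^*<\infty$, then $\|\rho\|_{L^\infty}+\|\na u\|_{L^\infty}$ is unbounded on $[0,T^*)$.
\end{lemma}

\begin{proof}
The theorems of \cite{LL} are stated for $P=\rho^\ga$. Their proofs use the pressure only through the bounds $|f|\le\rho^\ga$, $|\na f|\le C\rho^{\ga-1}|\na\rho|$ and the equation $f_t+u\cdot\na f+\zeta f\div u=0$, for $f=\rho^\zeta$ and $\zeta=\ga$. These also hold for $\zeta=\ga+i\omega$. Hence the proofs apply to $P=\rho^\ga+\ve\operatorname{Re}\rho^{\ga+i\omega}$. For densities of given mass supported in a fixed ball, the existence time in both theorems depends only on $\|\rho_0\|_{W^{1,4}}$, $\|\sqrt{\rho_0}u_0\|_{L^2}$ and $\|\na u_0\|_{L^2}$.

By uniqueness the solution is radial. So $u$ is irrotational, and
\begin{equation}\label{mom}
\rho\dot u=-\na Q,\qquad Q\triangleq P-\div u .
\end{equation}
In the unbounded vacuum region $Q$ is constant and square integrable, so it vanishes.

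Suppose that $T^*<\infty$ and that $\rho$ and $\na u$ are bounded. Then $|u|\le C|x|$, so $\rho$ and $\div u$ are supported in a fixed ball, and $\|\na u\|_{L^2}=\|\div u\|_{L^2}$ is bounded. Hoff's estimate \cite{Ho2} reads
\[
\frac d{dt}\int\rho|\dot u|^2dx+\mu\int|\na\dot u|^2dx\le C\int\bigl(|\na u|^4+(P+\rho P')^2|\na u|^2\bigr)dx\le C .
\]
With the Poincar\'e inequality it gives $\rho\dot u\in L^2(0,T^*;L^4)$. By \eqref{mom},
\[
\frac d{dt}\|\na\rho\|_{L^4}\le C\|\na\rho\|_{L^4}+C\|\rho\dot u\|_{L^4},
\]
so $\|\rho\|_{W^{1,4}}$ is bounded. The energy is bounded as well. Thus the solution extends beyond $T^*$, a contradiction.
\end{proof}

Let $r=|x|$, and write
\[
u=-w\,x,\qquad D\triangleq-\div u,\qquad Q=P+D .
\]
The flow is Lipschitz for $t<T^*$, so the gas occupies an annulus with inner radius $R(t)>0$. On this annulus we use the mass coordinate $y=\int_0^r\rho\,r'dr'\in[0,m]$. From now on, $\p_t$ is taken at fixed $y$. We set
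\[
W(t)\triangleq w(0,t)=-R'(t)/R(t).
\]

\begin{lemma}\label{lagr}
The functions $Q$ and $Q_y$ are continuous on $[0,m]\times[0,T^*)$, and $Q_t,Q_{yy}$ are continuous in the interior. They satisfy
\begin{gather}
rr_y=\frac1\rho,\qquad \rho_t=\rho D,\qquad w_t=w^2+Q_y,\qquad \rho r^2w_y=D-2w,\label{l1}\\
Q_t=\rho r^2Q_{yy}+2Q_y+S,\qquad S\triangleq D(Q-2w)+2w^2+(k-1)PD,\label{l2}\\
Q(0,t)=2W(t),\qquad Q(m,t)=0.\label{l3}
\end{gather}
\end{lemma}

\begin{proof}
The identities \eqref{l1} follow from the definitions, the mass equation and \eqref{mom}. In the cavity $Q$ is constant in space, so $u=-Wx$ and $Q=2W$ there. This gives \eqref{l3}. Differentiating $D=2w+\rho r^2w_y$ and using $(\rho r^2)_t=(D-2w)\rho r^2$, we obtain
\[
D_t=\rho r^2Q_{yy}+2Q_y+D(D-2w)+2w^2 .
\]
Adding $P_t=kPD$ gives \eqref{l2}. By \eqref{reg} and radial symmetry, $Q$ is continuous, and $\rho r^2$ and $S$ are locally H\"older continuous for $0<y<m$. Interior regularity follows from the Schauder theory.

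To see that $Q_y$ is continuous up to the boundary and up to $t=0$, put
\[
(f_1,f_2)_t\triangleq\int_0^m f_1f_2\,\frac{dy}\rho+\frac{R^2}2f_1(0)f_2(0).
\]
Up to a factor $2\pi$, this is the $L^2$ product over the cavity and the shell. Since $Q_t=2Q_y+S$ at $y=0$, the weak form of \eqref{l2} is
\[
(Q_t-S,f)_t+\int_0^mr^2Q_yf_y\,dy=0\qquad\mbox{for }f\in H^1(0,m),\ f(m)=0 .
\]
Both bilinear forms are Lipschitz in $t\in[0,T]$, because $D$ and $w$ are bounded. Let $H$ be the Hilbert space defined by $(\cdot,\cdot)_0$. By \eqref{reg}, $S\in H^1(0,T;H)$. By \eqref{comp}, the initial value of $Q_t-S$ computed from the equation is $\div g$, which is bounded. The standard regularity theorem for abstract parabolic equations, proved by difference quotients in time (see \cite[\S27]{Wl}), gives $Q_t\in C([0,T];H)$. Hence
\[
r^2Q_y=\frac{R^2}2(Q_t-S)(0,t)+\int_0^y(Q_t-S)\frac{dy'}\rho
\]
is continuous.
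\end{proof}

The last lemma of this section describes the linear response to the modulation and gives the sign on which the paper rests. For $\eta\ge0$, let
\[
\g(\eta)\triangleq e^{-\eta^2/2},\qquad L_0\triangleq\p_s+\eta\p_\eta .
\]

\begin{lemma}\label{profile}
There are smooth functions $q_1(\eta,s)$ and $V_1(\eta,s)$, periodic in $s$ with period $2\pi/\omega$, such that
\begin{equation}\label{lin}
L_0q_1=\p_\eta^2q_1+\Lambda'(s),\qquad q_1(0,s)=0,\qquad L_0V_1+V_1=\Lambda(s)-q_1,
\end{equation}
and
\begin{equation}\label{linb}
\begin{gathered}
|q_1|+|\p_sq_1|\le C\min\{\eta,1\},\qquad (1+\eta)|\p_\eta q_1|+(1+\eta)^2|\p_\eta^2q_1|\le C,\\
|V_1|+|\p_sV_1|+\eta|\p_\eta V_1|\le C .
\end{gathered}
\end{equation}
Let $\alpha=\alpha(\omega)$ be the mean value of the periodic function
\begin{equation}\label{J}
J(s)\triangleq-\int_0^\infty\g''\,V_1\bigl(q_1+\Lambda'(s)\bigr)d\eta .
\end{equation}
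Then there is $\omega_0\in(0,1/4]$ such that $\alpha>0$ for $0<\omega\le\omega_0$.
\end{lemma}

\begin{proof}
For complex $\zeta$ with $|\zeta|\le1/2$, let $n(\zeta)=2^{\zeta/2}\Gamma(1+\zeta/2)\neq0$ and
\[
Z(\eta)=\frac1{n(\zeta)}\int_0^\infty t^\zeta(t+\eta)e^{-t^2/2-\eta t}dt,\qquad Y(\eta)=\int_0^1t^\zeta Z(t\eta)dt .
\]
Integration by parts gives
\begin{equation}\label{Zp}
Z'=-\frac\zeta{n(\zeta)}\int_0^\infty t^\zeta e^{-t^2/2-\eta t}dt .
\end{equation}
Therefore
\[
Z''-\eta Z'=\zeta Z,\qquad Z(0)=1,\qquad (1+\zeta)Y+\eta Y'=Z .
\]
For $\zeta=i\omega$, the functions
\[
q_1=\operatorname{Re}\bigl(e^{i\omega s}(1-Z)\bigr),\qquad V_1=\operatorname{Re}\bigl(e^{i\omega s}Y\bigr)
\]
satisfy \eqref{lin} and \eqref{linb}, and
\[
\alpha=-\frac12\int_0^\infty\g''\operatorname{Re}\bigl(\overline Y(1+\zeta-Z)\bigr)d\eta .
\]

The functions $Z$ and $Y$ are analytic in $\zeta$ and bounded by $C(1+\eta)^{1/2}$. Their expansions are
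\[
Z=1-\zeta G+\zeta^2Z_2+\cdots,\qquad Y=1-\zeta(1+\tilde G)+\cdots,
\]
where, by \eqref{Zp},
\[
G(0)=0,\qquad G'(\eta)=\int_0^\infty e^{-t^2/2-\eta t}dt,\qquad \tilde G(\eta)=\int_0^1G(t\eta)dt,
\]
and
\[
G''-\eta G'=-1,\qquad Z_2''-\eta Z_2'=-G .
\]
It follows that
\begin{equation}\label{alpha}
\alpha=\frac{\omega^2}2\int_0^\infty\g''\bigl((1+G)(1+\tilde G)-Z_2\bigr)d\eta+O(\omega^3).
\end{equation}

For $f$ whose derivatives grow at most polynomially,
\[
\int_0^\infty\g''f\,d\eta=\int_0^\infty\eta\g f'd\eta=-\frac12\int_0^\infty\eta^2\g\,(f''-\eta f')d\eta .
\]
In particular $\int_0^\infty\g''G\,d\eta=c_*\triangleq\sqrt{\pi/8}$. The function $G$ is increasing and strictly concave, with $G'(0)=2c_*$. Hence $G(\eta)<2c_*\eta$ for $\eta>0$, and $\tilde G'(\eta)=\int_0^1tG'(t\eta)dt\ge G'(\eta)/2$. We obtain
\[
\int_0^\infty\g''(1+G)(1+\tilde G)d\eta\ge\int_0^\infty\eta\g\,(G'+\tilde G')d\eta\ge\frac32c_*,
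\]
whereas, since $\eta^2\g=\g''+\g$,
\[
\int_0^\infty\g''Z_2\,d\eta=\frac12\int_0^\infty(\g''+\g)G\,d\eta<\frac12(c_*+2c_*)=\frac32c_* .
\]
Thus the integral in \eqref{alpha} is positive.
\end{proof}

\section{A priori estimates (I): pointwise bounds}

In the rest of the paper $\omega\in(0,\omega_0]$ is fixed. We set
\[
\kappa\triangleq\frac{\ga-1}{2\ga},\qquad M_*\triangleq\frac{\alpha\ve^2}\kappa=2\ga\alpha\,\ve^{-4}.
\]
As long as $W>0$, we define a density scale, a sound speed, a Mach number and new coordinates by
\[
\bar\rho\triangleq W^{1/\ga},\quad \bar c\triangleq W^\kappa,\quad M\triangleq\frac{RW}{\bar c},\quad \eta\triangleq\frac{\bar c\,y}R,\quad s\triangleq\log\bar\rho,\quad \sigma\triangleq\int_0^tWdt'.
\]
The variable $\eta$ ranges over $[0,\eta_m(t)]$, where $\eta_m=\bar c\,m/R$. The normalized unknowns are
\[
(q,p,d,h)\triangleq\frac{(Q,P,D,w)}W,\qquad A\triangleq\frac{r^2}{R^2},\qquad V\triangleq\frac{\bar\rho}{\rho A}.
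\]
Thus
\begin{equation}\label{alg}
d=q-p,\qquad p=(AV)^{-\ga}\bigl(1+\ve\Lambda(s-\log(AV))\bigr).
\end{equation}

Let $\D\triangleq W^{-1}\p_t$ be the derivative in $\sigma$ along particle paths. Put $j\triangleq q_\eta(0,t)/M$ and $\tk\triangleq\kappa(1+j)$. Lemma \ref{lagr} gives
\begin{equation}\label{par}
\D W=(1+j)W,\quad \D s=\frac{1+j}\ga,\quad \D\eta=(1+\tk)\eta,\quad \D M=(j-\tk)M,
\end{equation}
as well as
\begin{align}
\D q&=V^{-1}q_{\eta\eta}+2M^{-1}q_\eta+d(q-2h)+2h^2-(1+j)q+(k-1)pd,\label{eq}\\
\D p&=p(kd-1-j),\label{ep}\\
\D V&=-\bigl(1+\tk+q-2h-\D\log M\bigr)V+pV,\label{eV}\\
\D(Mh)&=Mh(h-1-\tk)+q_\eta,\label{eh}\\
MA_\eta&=2AV,\qquad Mh_\eta=V(q-2h)-pV,\qquad \D A=2(1-h)A.\label{eA}
\end{align}
At $\eta=0$ we have $q=2$ and $h=A=1$.

We compare the solution with a steady inflow corrected by $q_1$. Let
\[
\chi\triangleq\frac{M_*}{M_*+\eta},\qquad \theta\triangleq1-\chi,\qquad z\triangleq q-2\chi-\ve\chi\,q_1(\eta,s).
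\]
Note that $\eta\chi=M_*\theta$ and $\eta\chi'=-\chi\theta$. We assume that the cavity data satisfy, at $t=0$,
\begin{equation}\label{data}
\begin{cases}
W>0,\qquad |M/M_*-1|\le\ve^{1/2},\qquad \chi(\eta_m)\le\ve,\qquad \int_0^1V d\eta\le2,\\
|z|\le\ve^2\min\{\eta,1\},\qquad p\le\chi+2\ve,\qquad V\ge\chi^2/2\quad\mbox{for all }\eta,\\
V\le1+\ve+\ve^3/\eta\quad\mbox{for }\eta\le1,\qquad p\ge\chi-2\ve\quad\mbox{for }\eta\ge1 .
\end{cases}
\end{equation}

The barrier for $z$ is
\begin{equation}\label{B}
B\triangleq B_0+c_1\ve^{3/2}\xi,\qquad B_0\triangleq\ve^{3/2}\phi,
\end{equation}
where
\[
\phi(\eta)\triangleq e^{K\theta}\phi_0(\eta\chi),\qquad \phi_0(\tau)\triangleq\int_0^\tau(1+\sqrt{\tau'})^{-4/3}d\tau',\qquad \xi\triangleq\int_0^\eta A^{-M_*/2}d\eta'.
\]
The constants $K\ge1$ and $c_1\in(0,1]$ will be fixed in Lemma \ref{barrier}. In this section $C$, $c$ and the constants in $O(\cdot)$ depend only on $\omega$, while $C_K$ may also depend on $K$. We always take $\ve$ small in terms of $\omega$, $K$ and $c_1$.

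The purpose of this section and the next is to prove the following proposition.

\begin{proposition}\label{prop}
There are $K$, $c_1$ and $\ve_0>0$, depending only on $\omega$, such that the following holds for $\ve\le\ve_0$. Assume \eqref{data}, let $T<T^*$, and suppose that on $[0,T]$
\begin{equation}\label{boot}
W>0,\qquad p\le2,\qquad |z|\le B,\qquad |M/M_*-1|\le\ve^{1/4}.
\end{equation}
Then on $[0,T]$
\begin{equation}\label{impr}
|j|\le C\ve^5,\qquad p\le\frac32,\qquad |z|\le\frac B2,\qquad |M/M_*-1|\le\frac12\ve^{1/4}.
\end{equation}
\end{proposition}

The hypotheses of Proposition \ref{prop} are in force until the end of Section 4. We first note their direct consequences. Since $p\le2$, we have $\rho\le3\bar\rho$. So $A_\eta\ge1/(2M_*)$ by \eqref{eA}, and
\begin{equation}\label{xi}
0<\xi_\eta\le\Bigl(1+\frac\eta{2M_*}\Bigr)^{-M_*/2}\le C(1+\eta)^{-3}.
\end{equation}
The function $b\triangleq\ve+B_0$ is increasing in $\eta$, and
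\begin{equation}\label{Bsize}
B_0\le C_K\min\{\ve^{1/6},\ve^{3/2}\eta^{1/3},\ve^{3/2}\eta\},\qquad B_0\ge c\bigl(\ve^{3/2}+\ve^{1/6}\theta^{1/3}\bigr)\quad\mbox{for }\eta\ge1 .
\end{equation}
Hence
\begin{equation}\label{qb}
|q-2\chi|\le Cb\quad\mbox{for all }\eta,\qquad |q-2|\le C\ve\eta\quad\mbox{for }\eta\le1,\qquad |j|\le C\ve^5 .
\end{equation}
In particular $0<\tk\le\ve^6$, and both $\eta$ and $b$ increase along particle paths.

\begin{lemma}\label{dens}
For all $\eta$,
\begin{equation}\label{d0}
p\le\chi+Cb,\qquad V\ge c\chi^2,\qquad |h-1|\le C\ve^4\eta .
\end{equation}
For $\eta\le1$,
\begin{equation}\label{d1}
1-C\ve\le V\le1+C\ve+2\ve^3/\eta,\qquad A=1+O(\ve^4),\qquad |h_\eta|\le C\ve^4 .
\end{equation}
For $\eta\ge1$,
\begin{equation}\label{d2}
|p-\chi|+|d-\chi|+|\rho/\bar\rho-\chi|\le Cb,\qquad |h-\chi|\le C(\theta b+\theta\ve^{1/4}+\ve^4)\le Cb .
\end{equation}
For $1\le\eta\le9M_*$,
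\begin{equation}\label{d3}
V=\chi+O(b),\qquad A=1+O(\ve^4\eta).
\end{equation}
\end{lemma}

\begin{proof}
First, let $\Pi=p-\chi$. Then $d=\chi-\Pi+O(b)$ by \eqref{qb}, and \eqref{ep} gives
\begin{equation}\label{Pi}
\D\Pi=-\Pi-\Pi^2+O(b).
\end{equation}
Since $b$ increases along paths, $\Pi\le Cb$.

Next, let $\eta\le1$. By \eqref{alg} we have $ApV\le1+C\ve$, and by \eqref{eA},
\[
(A(h-1))_\eta=\tfrac12(q-2)A_\eta-M^{-1}ApV .
\]
Since $A$ is increasing, this and \eqref{qb} give $|h-1|\le C\ve\eta$. Hence
\begin{equation}\label{q2h}
|q-2h|\le C\ve\eta\qquad\mbox{for }\eta\le1 .
\end{equation}
Let $\eta^0$ be the initial value of $\eta$ on a particle path. The ratio $\eta^0/\eta\le1$ depends only on $t$. The coefficient in parentheses in \eqref{eV} is $1+O(\ve)$. By \eqref{par}, \eqref{boot} and \eqref{q2h}, its integral in $\sigma$ along the path is $\log(\eta/\eta^0)+O(\ve^{1/4})$. As $pV\le1+C\ve$, we get
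\[
V(\eta,t)\le1+C\ve+2\frac{\eta^0}\eta\bigl(V(\eta^0,0)-1-\ve\bigr)_+ .
\]
With \eqref{data}, this proves the upper bound for $V$ in \eqref{d1}, and also $\int_0^1Vd\eta\le C$. The bounds for $A$ and $h_\eta$ in \eqref{d1} now follow from \eqref{eA} and \eqref{q2h}. The lower bound for $V$ follows from $p\le1+C\ve$ and \eqref{alg}.

Every path in $\{\eta\ge1\}$ starts at $t=0$ or enters through $\eta=1$. In either case $\Pi\ge-C\ve$ at that moment. So \eqref{Pi} gives $\Pi\ge-Cb$ for $\eta\ge1$. Since $\rho/\bar\rho=p+O(\ve)$, the first estimate in \eqref{d2} follows.

To estimate $h$, define $\eta_1$ by $b(\eta_1)=c_2\chi(\eta_1)$, where $c_2>0$ is a small constant depending only on $\omega$. Then $9M_*<\eta_1<\eta_m$. The function $\beta=b/\chi+\ve^{1/4}$ is increasing, and $\beta\le2c_2$ on $[1,\eta_1]$. On this interval \eqref{eA} gives
\[
A_\eta=\frac{2\bar\rho}{M\rho}=(\chi^{-2})'(1+O(\beta)),\qquad (Ah)_\eta=\frac{\bar\rho\,d}{M\rho}=(\chi^{-1})'(1+O(\beta)).
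\]
Integrating from $\eta=1$ and using \eqref{d1}, we find
\[
A=\chi^{-2}\bigl(1+O(\theta\beta+\ve^4)\bigr),\qquad Ah=\chi^{-1}\bigl(1+O(\theta\beta+\ve^4)\bigr).
\]
Since $\theta\ve^{1/4}\le b$ by \eqref{Bsize}, this proves \eqref{d3}, and \eqref{d2} for $\eta\le\eta_1$. For $\eta\ge\eta_1$ we have $\chi\le Cb$ and $\theta\ge1/2$. The identity $(Ah)_\eta=\frac12A_\eta d$ shows that $h(\eta)$ is a convex combination of $h(\eta_1)$ and the values of $d/2$ on $[\eta_1,\eta]$. Hence $|h|\le Cb$, which completes the proof of \eqref{d2}.

Finally, the bound for $h$ in \eqref{d0} follows from \eqref{d1} and \eqref{d2}. The bound for $V$ is already known for $\eta\le9M_*$. For larger $\eta$ it follows from \eqref{data} and
\[
\D\log(V/\chi^2)=2h-d-1+2\theta+O(\ve^5)=\theta+O(b)>0 .\qedhere
\]
\end{proof}

We now estimate $z$ by means of the parabolic operator
\[
\LL\triangleq\D-V^{-1}\p_\eta^2-2M^{-1}\p_\eta+\theta .
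\]

\begin{lemma}\label{resid}
There is $C_1\ge1$, depending only on $\omega$, such that
\begin{equation}\label{Lz}
|\LL z|\le\begin{cases}C\ve^2+C\ve^{5/2}V^{-1}\eta^{-1/2},&\eta\le1,\\
C_1\chi\theta B_0+C_K\ve^{1/12}B_0,&\eta\ge1.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Put $f=q-2\chi=\ve\chi q_1+z$ and $\Omega=h-\chi$. From \eqref{eq}, \eqref{par}, \eqref{linb} and $V\ge c\chi^2$ we get
\begin{align}
\LL f&=(d-\chi)f+(4\chi-2d+2\Omega)\Omega+(k-1)pd+O(\ve^4),\label{Lf}\\
\LL(\chi q_1)&=L_0q_1-\chi V^{-1}\p_\eta^2q_1+O(\theta+\ve^4).\label{Lq}
\end{align}

Let $\eta\ge1$. By \eqref{lin}, the right-hand side of \eqref{Lq} equals
\[
\Lambda'(s)+(1-\chi/V)\p_\eta^2q_1+O(\theta+\ve^4)=\Lambda'(s)+O(\theta+b).
\]
Here we used \eqref{d3} for $\eta\le M_*$, and $\chi V^{-1}|\p_\eta^2q_1|\le C\chi^{-1}\eta^{-2}$ for $\eta\ge M_*$. By \eqref{d2},
\[
(k-1)pd=\ve\Lambda'(s)+O(\ve(\theta+b)).
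\]
Indeed, this is trivial if $\theta\ge1/2$, and otherwise $\log\rho-s=O(\theta+b)$. The first two terms in \eqref{Lf} are $O(b^2+\chi|\Omega|)$. Hence
\[
|\LL z|\le C_1\chi\theta B_0+C\bigl(\ve^2+\ve^{1/4}\theta+B_0^2\bigr),
\]
and \eqref{Bsize} gives \eqref{Lz}.

Let $\eta\le1$, and put $\delta\triangleq\min\{1,\ve^3/\eta\}$. By \eqref{d1} and \eqref{alg},
\begin{equation}\label{tail}
|V^{-1}-1|+|pV-1|+|d-1|+|\Lambda'(\log\rho)-\Lambda'(s)|\le C(\ve+\delta).
\end{equation}
Moreover $|f|\le C\ve\eta$, $|L_0q_1|\le C\eta$, $\eta\delta\le\ve^3$ and $|\Omega|+\theta\le C\ve^4$. Therefore
\begin{align*}
\LL f&=\ve V^{-1}\Lambda'(s)+O(\ve^2+\ve\delta V^{-1}),\\
\LL(\chi q_1)&=V^{-1}\Lambda'(s)+(1-V^{-1})L_0q_1+O(\ve^4)=V^{-1}\Lambda'(s)+O(\ve).
\end{align*}
Since $\delta\le\ve^{3/2}\eta^{-1/2}$, we obtain \eqref{Lz}.
\end{proof}

\begin{lemma}\label{barrier}
For $K=2C_1$ and a suitable $c_1$, we have $|z|\le B/2$.
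\end{lemma}

\begin{proof}
We begin with $\phi$. The function $\tau^{2/3}\phi_0'(\tau)$ is increasing, so $\tau\phi_0'\ge\phi_0/3$. Consequently
\[
\D\phi\ge\eta\phi'\ge\chi\bigl(\tfrac13+K\theta\bigr)\phi .
\]
Write $\phi=\Phi(\eta\chi)$, where $\Phi(\tau)=e^{K\tau/M_*}\phi_0(\tau)$. On $(0,M_*)$ we have $0<\Phi'\le C_K$ and $\Phi''\le\phi_0''+C_K\ve^4$. The function $\eta\chi$ is concave, with derivative $\chi^2$. Using $V\ge c\chi^2$, we obtain
\begin{equation}\label{Lphi}
\LL\phi\ge\bigl(\tfrac13+K\chi\theta\bigr)\phi+V^{-1}\chi^4|\phi_0''(\eta\chi)|-C_K\ve^4 .
\end{equation}

The function $\xi$ is needed because the diffusion coefficient $V^{-1}$ vanishes at the cavity. By \eqref{par} and \eqref{eA},
\[
\xi_{\eta\eta}=-\frac{M_*}MV\xi_\eta,\qquad \D\xi=(1+\tk)\xi+M_*\int_0^\eta(h-1)\xi_\eta\,d\eta'.
\]
Thus \eqref{xi} and \eqref{d0} give
\[
\LL\xi\ge\tfrac12\xi_\eta-C_2\min\{\eta,1\},
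\]
where $C_2$ depends only on $\omega$. Since $\phi\ge c\min\{\eta,1\}$, we can fix $c_1$ so that $c_1C_2\min\{\eta,1\}\le\phi/6$. For $\eta\le1$ we have $|\phi_0''(\eta\chi)|\ge c\eta^{-1/2}$, and $\xi_\eta\ge c$ by \eqref{d1}. Combining these facts with \eqref{Lphi}, we get for small $\ve$
\[
\LL B\ge\begin{cases}c\,\ve^{3/2}\bigl(c_1+V^{-1}\eta^{-1/2}\bigr),&\eta\le1,\\
\bigl(\frac17+K\chi\theta\bigr)B_0,&\eta\ge1.\end{cases}
\]
By \eqref{Lz}, it follows that $\LL(B/2\pm z)>0$ for $0<y<m$ and $0<t\le T$.

It remains to check the parabolic boundary. At $y=0$ we have $z=B=0$. At $t=0$ we have $|z|\le B/2$ by \eqref{data}. At $y=m$ we have $q=0$, so $|z|\le3\chi\le3\ve\le B/2$ by \eqref{data} and \eqref{Bsize}. Since $\theta\ge0$, the functions $B/2\pm z$ cannot have a negative minimum on $[0,m]\times[0,T]$.
\end{proof}

\section{A priori estimates (II): the Mach number}

Now that $K$ and $c_1$ are fixed, all constants depend only on $\omega$. We first expand the quantity that drives the Mach number.

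\begin{lemma}\label{second}
With $J$ as in \eqref{J},
\begin{equation}\label{I}
\int_0^{1/\ve}\g''\bigl((q-2h)(1-V)+pV\bigr)d\eta=\ve^2J(s)+O\bigl(\ve^{5/2}+\ve^2e^{-\sigma}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\ve^{3/2}\le\eta\le1/\ve$. In this range $b\le C\ve$. Lemma \ref{dens} gives $V=1+O(\ve)$ and $A,h=1+O(\ve^3)$. Hence, by \eqref{boot} and \eqref{alg},
\begin{equation}\label{exp}
\begin{aligned}
q-2h&=\ve q_1+O\bigl(\ve^{3/2}(1+\eta)\bigr),\\
pV&=1+\ve\Lambda(s)-\ve\Lambda'(s)(V-1)+O(\ve^3).
\end{aligned}
\end{equation}
By \eqref{eV} and \eqref{lin}, the function $E=V-1-\ve V_1$ satisfies
\[
\D E=-E+O\bigl(\ve^{3/2}(1+\eta)\bigr).
\]
Follow a particle path backwards until $t=0$ or $\eta=\ve^{3/2}$. At that point $E=O(\ve)$. In the second case the elapsed $\sigma$-time is at least $\frac12\log(\eta\ve^{-3/2})$. Thus
\[
|E|\le C\ve^{3/2}(\eta+\eta^{-1/2})+C\ve e^{-\sigma}.
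\]
Together with \eqref{exp}, this gives
\begin{align*}
(q-2h)(1-V)+pV={}&1+\ve\Lambda(s)-\ve^2V_1\bigl(q_1+\Lambda'(s)\bigr)\\
&+O\bigl(\ve^{5/2}(\eta+\eta^{-1/2})+\ve^2e^{-\sigma}\bigr).
\end{align*}

For $\eta\le\ve^{3/2}$ the same formula holds with the error $O(\ve+\delta)$, by \eqref{d1}, \eqref{q2h} and \eqref{tail}. The integral of this error over $(0,\ve^{3/2})$ is $O(\ve^{5/2})$. Since $\int_0^\infty\g''d\eta=0$, the term $1+\ve\Lambda(s)$ makes an exponentially small contribution. This proves \eqref{I}.
\end{proof}

\begin{lemma}\label{mach}
It holds that $|M/M_*-1|\le C\ve^{1/2}$ on $[0,T]$.
\end{lemma}

\begin{proof}
Put $a=M(h-1)$, and regard it as a function of $(\eta,\sigma)$. Then $a=0$ at $\eta=0$. By \eqref{eA} and Lemma \ref{dens}, $|a_\eta|\le C$ for $\eta\le1/\ve$. In this range \eqref{eh} becomes
\[
\frac{dM}{d\sigma}+\kappa M+\p_\sigma a=q_\eta+a-\eta a_\eta+O\bigl(\ve^4(1+\eta^2)\bigr).
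\]
We multiply by $\eta\g=-\g'$ and integrate over $(0,1/\ve)$. Up to exponentially small terms, the weight has integral $1$, and integration by parts gives
\[
\int_0^{1/\ve}\eta\g\,(q_\eta+a-\eta a_\eta)d\eta=\int_0^{1/\ve}\g''(q-a_\eta)d\eta .
\]
By \eqref{eA} and \eqref{d0},
\[
q-a_\eta=(q-2h)(1-V)+pV+2+O(\ve^4\eta).
\]
Lemma \ref{second} therefore yields
\begin{equation}\label{Mode}
\frac d{d\sigma}\Bigl(M+\int_0^{1/\ve}\eta\g\,a\,d\eta\Bigr)+\kappa M=\ve^2J(s)+O\bigl(\ve^{5/2}+\ve^2e^{-\sigma}\bigr).
\end{equation}

Let $J_1(s)=\int_0^s(J-\alpha)ds'$. This function is periodic, hence bounded. Set
\[
\tilde M=M+\int_0^{1/\ve}\eta\g\,a\,d\eta-\ve^2J_1(s).
\]
Then $|\tilde M-M|\le C$. Since $ds/d\sigma=1+O(\ve^5)$ and $\alpha\ve^2=\kappa M_*$, \eqref{Mode} becomes
\[
\frac d{d\sigma}(\tilde M-M_*)=-\kappa(\tilde M-M_*)+O\bigl(\ve^{5/2}+\ve^2e^{-\sigma}\bigr).
\]
Integrating and using \eqref{data}, we conclude that
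\[
|M-M_*|\le\ve^{1/2}M_*+C+C\ve^{5/2}/\kappa\le C\ve^{1/2}M_* .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
For small $\ve$, the four inequalities in \eqref{impr} follow from \eqref{qb}, \eqref{d0}, Lemma \ref{barrier} and Lemma \ref{mach}, respectively.
\end{proof}

\section{Proof of Theorem \ref{t1}}

Let $\ve_0$ be as in Proposition \ref{prop}, decreased if necessary. Set $\ga_0=1+\ve_0^6$, and let $\ve\le\ve_0$.

\medskip
\emph{Step 1. Cavity data that satisfy \eqref{data} lead to blowup.}
By Lemma \ref{lagr}, $z_y$ and $B_y$ are continuous on $[0,m]\times[0,T]$ as long as $W>0$. At $y=0$ we have $z=B=0$ and $B_y>0$. Hence $z/B$ extends continuously to this closed rectangle. At $t=0$, the conditions \eqref{boot} hold with room to spare. Proposition \ref{prop} and a continuity argument show that \eqref{boot} and \eqref{impr} hold on all of $[0,T^*)$. Here $W$ stays positive because
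\begin{equation}\label{W}
W'=(1+j)W^2,\qquad |j|\le C\ve^5\le\tfrac12 .
\end{equation}
Since $W$ is finite for $t<T^*$, \eqref{W} implies $T^*\le2/W(0)<\infty$.

The matrix $\na u$ is symmetric, with eigenvalues $-w$ and $w-D$. In the cavity $w=W$ and $D=2W$. Outside the shell $D=0$, and $r^2w$ does not depend on $r$. Together with Lemma \ref{dens}, this gives
\[
cW^{1/\ga}\le\|\rho\|_{L^\infty}\le3W^{1/\ga},\qquad cW\le\|\na u\|_{L^\infty}\le CW .
\]
By Lemma \ref{local}, $W(t)\to\infty$ as $t\to T^*$. Then \eqref{W} gives
\[
(T^*-t)W(t)=1+O(\ve^5).
\]
Finally, $R=MW^{\kappa-1}$, the speed of the boundary of the cavity is $RW=MW^\kappa$, and $M$ stays between $M_*/2$ and $2M_*$. This proves \eqref{rates}.

\medskip
\emph{Step 2. Such data exist.}
Let $\psi\in C^\infty(\mathbb R)$ be nondecreasing, with $\psi(\tau)=0$ for $\tau\le0$, $\psi(\tau)=e^{-1/\tau}$ for small $\tau>0$, and $\psi(\tau)=1$ for $\tau\ge1$. Put $R_0=M_*$, $R_1=\ve^{-3}M_*$, and
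\[
\rho_0(r)=\frac{R_0}r\,\psi\Bigl(\frac{r-R_0}{\ve^3}\Bigr)\psi(R_1-r),\qquad \eta(r)=\frac1{R_0}\int_0^r\rho_0\,r'dr',\qquad \eta_m=\eta(R_1).
\]
Define
\[
q_0(\eta)=\chi(\eta)\bigl(2+\ve q_1(\eta,0)\bigr)\psi(\eta_m-\eta),\qquad
u_0=-\frac x{r^2}\int_0^r\bigl(q_0(\eta(r'))-P(\rho_0(r'))\bigr)r'dr'.
\]
The function $P(\rho_0)$ is smooth by the choice of $\psi$. Thus $u_0$ is smooth. It equals $-x$ for $r\le R_0$, and it is a multiple of $x/r^2$ for $r\ge R_1$. Moreover, $P(\rho_0)-\div u_0=q_0(\eta(r))$. Hence \eqref{comp} holds with $g=q_0'(\eta(r))\,x/R_0\in C_0^\infty(\rr)$, and $(\rho_0,u_0)$ are cavity data.

For these data $W=\bar\rho=\bar c=1$, $s=0$ and $M=M_*$, and $\eta(r)$ is the coordinate of Section 3. On the shell we have $\eta\le r-R_0\le\eta+2$, so that
\[
\frac{R_0}r\le\chi\le\frac{R_0}{r-2},\qquad \chi\le2\ve^3\quad\mbox{for }\eta\ge\eta_m-1 .
\]
The function $z$ vanishes for $\eta\le\eta_m-1$, and $|z|\le6\ve^3$ elsewhere. The conditions on $p$ in \eqref{data} follow from $|p-\rho_0|\le\ve+\ve^6$. Also $V\ge R_0/r\ge\chi/2$.

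It remains to check the conditions on $V$ for $\eta\le1$. If $r-R_0\le\ve^3$, the monotonicity of $\psi$ gives $\eta\le\ve^3\psi((r-R_0)/\ve^3)$, so $V\le\ve^3/\eta$. On the rest of $\{\eta\le1\}$ we have $V\le1$. Finally, $Vd\eta=(R_0/r)dr$, so $\int_0^1Vd\eta\le1+\ve^3$. Thus \eqref{data} holds, and Theorem \ref{t1} follows from Step 1. \qed

\begin{thebibliography}{99}\small

\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids. Forum Math. Pi 13 (2025), e6.

\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani, Non-radial implosion for compressible Euler and Navier-Stokes in $\mathbb T^3$ and $\mathbb R^3$. arXiv:2310.05325.

\bibitem{CK} H. J. Choe, H. Kim, Global existence of the radially symmetric solutions of the Navier-Stokes equations for the isentropic compressible fluids. Math. Methods Appl. Sci. 28 (2005), 1--28.

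\bibitem{CDNP} P. Constantin, T. D. Drivas, H. Q. Nguyen, F. Pasqualotto, Compressible fluids and active potentials. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020), 145--180.

\bibitem{DM} R. Danchin, P. B. Mucha, Compressible Navier-Stokes equations with ripped density. Comm. Pure Appl. Math. 76 (2023), 3437--3492.

\bibitem{DWYZ} S. Ding, H. Wen, L. Yao, C. Zhu, Global spherically symmetric classical solution to compressible Navier-Stokes equations with large initial data and vacuum. arXiv:1103.1429.

\bibitem{FHL} J. Fan, X. Huang, M. Lei, Global strong solvability of the two-dimensional compressible Navier-Stokes equations for large initial data. arXiv:2611.29893.

\bibitem{FJLL} X. Fan, S. Jiang, J. Li, B. L\"u, Global strong solutions and large-time behavior for the two-dimensional compressible flow with general bulk viscosity. arXiv:2611.20577.

\bibitem{Fe} E. Feireisl, Dynamics of Viscous Compressible Fluids. Oxford University Press, 2004.

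\bibitem{FK} S. Filippas, R. V. Kohn, Refined asymptotics for the blowup of $u_t-\Delta u=u^p$. Comm. Pure Appl. Math. 45 (1992), 821--869.

\bibitem{Ho1} D. Hoff, Spherically symmetric solutions of the Navier-Stokes equations for compressible, isothermal flow with large, discontinuous initial data. Indiana Univ. Math. J. 41 (1992), 1225--1302.

\bibitem{Ho2} D. Hoff, Global solutions of the Navier-Stokes equations for multidimensional compressible flow with discontinuous initial data. J. Differential Equations 120 (1995), 215--254.

\bibitem{HL} X. Huang, J. Li, Global well-posedness of classical solutions to the Cauchy problem of two-dimensional barotropic compressible Navier-Stokes system with vacuum and large initial data. SIAM J. Math. Anal. 54 (2022), 3192--3214.

\bibitem{HSYY} X. Huang, M. Su, W. Yan, R. Yu, Global large strong solutions to the radially symmetric compressible Navier-Stokes equations in 2D solid balls. arXiv:2310.05040.

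\bibitem{Hu} C. Hunter, On the collapse of an empty cavity in water. J. Fluid Mech. 8 (1960), 241--263.

\bibitem{JZ} S. Jiang, P. Zhang, On spherically symmetric solutions of the compressible isentropic Navier-Stokes equations. Comm. Math. Phys. 215 (2001), 559--581.

\bibitem{LWX} H.-L. Li, Y. Wang, Z. Xin, Non-existence of classical solutions with finite energy to the Cauchy problem of the compressible Navier-Stokes equations. Arch. Ration. Mech. Anal. 232 (2019), 557--590.

\bibitem{LL} J. Li, Z. Liang, On classical solutions to the Cauchy problem of the two-dimensional barotropic compressible Navier-Stokes equations with vacuum. arXiv preprint, 2013; J. Math. Pures Appl. 102 (2014), 640--671.

\bibitem{LX} J. Li, Z. Xin, Global well-posedness and large time asymptotic behavior of classical solutions to the compressible Navier-Stokes equations with vacuum. Ann. PDE 5 (2019), Paper No. 7.

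\bibitem{LLY} Q. Li, Z. Liang, Z. Ye, Global large-data strong solutions to the 2D barotropic compressible Navier-Stokes equations with linear bulk viscosity. arXiv:2611.29247.

\bibitem{Li} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models. Oxford University Press, 1998.

\bibitem{LS} B. L\"u, X. Song, Global well-posedness of two-dimensional compressible Navier-Stokes equations with vacuum under a scaling-invariant smallness condition. arXiv:2611.22325.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, II. Ann. of Math. (2) 196 (2022), 567--778 and 779--889.

\bibitem{Va} V. A. Vaigant, An example of the nonexistence globally in time of a solution of the Navier-Stokes equations for a compressible viscous barotropic fluid. Dokl. Akad. Nauk 339 (1994), 155--156.

\bibitem{VK} V. A. Vaigant, A. V. Kazhikhov, On existence of global solutions to the two-dimensional Navier-Stokes equations for a compressible viscous fluid. Sib. Math. J. 36 (1995), 1108--1141.

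\bibitem{WW} H. Wen, J. Wu, Global strong solutions to isentropic compressible Navier-Stokes equations under a scaling-invariant smallness condition in $\mathbb R^2$. arXiv:2611.22324.

\bibitem{Wl} J. Wloka, Partial Differential Equations. Cambridge University Press, 1987.

\bibitem{Xi} Z. Xin, Blowup of smooth solutions to the compressible Navier-Stokes equation with compact density. Comm. Pure Appl. Math. 51 (1998), 229--240.

\end{thebibliography}
\end{document}
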